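\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\ez}{\mathbf{e}_z}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\lm}{\lambda}
\newcommand{\va}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\title[The uniqueness threshold for the Darcy-Boussinesq system]
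{Sharp Uniqueness and Non-uniqueness for the Darcy-Boussinesq System in Layered Porous Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that weak solutions of the unforced three-dimensional Darcy-Boussinesq system are unique for initial data in $L^3$, and that uniqueness fails in $L^{3,\infty}$. The data with a continuum of weak solutions are dense in $L^p$ for every $2\le p<3$, although every weak solution satisfies the energy equality and is piecewise smooth for positive time. Porosity, permeability and diffusivity may all jump between layers.
\end{abstract}
\maketitle

\section{Introduction}
A heavy fluid resting on a lighter one in a porous medium tends to overturn. The standard model for the resulting convection is the Darcy-Boussinesq system; see Nield and Bejan \cite{NB} for the physics, and Fabrie \cite{Fa} and Ly and Titi \cite{LT} for the theory of strong solutions in a homogeneous medium.

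Geological media, such as those used to store carbon dioxide, are often layered. The analysis of this case was begun by Cao, Niu and Wang \cite{CNW}. For constant porosity they constructed weak solutions from $L^2$ data and piecewise $H^2$ solutions from $H^1$ data. They proved uniqueness for $L^2$ data in two dimensions, and for $H^1$ data and constant porosity in three dimensions. Singular limits of the model were then studied in \cite{DW,SW,SWW}, again with constant porosity. The best three-dimensional uniqueness theorem that we know for the layered model is that of Sha, Wang and Wu \cite{SWW}, for data with $s>1/2$ derivatives in $L^2$. These works leave open the case of discontinuous porosity, and the uniqueness of three-dimensional weak solutions.

In this paper we settle both questions. Existence and regularity hold for any piecewise constant porosity (Theorems \ref{th-ex} and \ref{th-reg}). In three dimensions, weak solutions are unique for data in $L^3$, and more generally in the Lorentz spaces $L^{3,q}$, $q<\infty$. Our main result, Theorem \ref{th-main}, shows that this is optimal: \emph{there is an explicit function $F$ with $|F(\bx)|\le C/|\bx|$ such that every datum which differs from a suitably normalized and localized copy of $F$ by an $L^3$ function has a continuum of weak solutions.} No force is used. To our knowledge this is new even for a homogeneous medium.

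The system has the scaling of the Navier-Stokes equations, and our question is the analogue of the uniqueness problem for Leray-Hopf solutions. There, Jia and \v{S}ver\'ak \cite{JS} proposed to derive non-uniqueness from an unstable self-similar solution. This was carried out with a force by Albritton, Bru\'e and Colombo \cite{ABC}, and without a force, by a computer-assisted proof, by Hou, Wang and Yang \cite{HWY}; see also \cite{CIJP}. For active scalars, non-uniqueness is known for the porous media equation without diffusion \cite{CFG}, and for the dissipative SQG equation with a force \cite{MS}. Our proof uses instead a transfer of information from small to large scales through infinitely many stages. This idea appears in the work of Palasek \cite{Pa} and of Coiculescu and Palasek \cite{CP}. The closest work in spirit is that of Hou, Qin, Song and Zhang \cite{HQSZ}, who construct non-unique unforced Leray-Hopf solutions analytically, from Gaussian swirls and a transfer of stress across scales. In our construction the amplifier is the Rayleigh-Taylor instability, and the quantity transferred is a dipole moment. Since convection can only lower the center of mass, each stage acts as a switch with two robust states. No result of these papers is used.

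Section 2 contains the formulation and a linear lemma. Weak solutions are constructed in section 3. Section 4 treats regularity and uniqueness, and section 5 non-uniqueness. We close with some remarks in section 6.

\section{Formulation of the Problem}
\subsection{Physical model}
Let $d=2,3$ and $\Omega=(\R/L\mathbb Z)^{d-1}\times(-H,0)$, with points $\bx=(x,z)$. Given $-H=z_\ell<\dots<z_0=0$, the layers are $\Omega_j=\{z_j<z<z_{j-1}\}$. The permeability $K$, porosity $b$ and diffusivity $D$ equal arbitrary positive constants $K_j,b_j,D_j$ in $\Omega_j$. After the remaining physical constants are absorbed into $K$ and the pressure, the system reads
\begin{equation}\label{sys}
\dv\bu=0,\qquad \bu=-K(\na P+\phi\,\ez),\qquad
b\,\pa_t\phi+\bu\cdot\na\phi-\dv(bD\na\phi)=0 .
\end{equation}
The quantities $\bu\cdot\ez$, $P$, $\phi$ and $bD\pa_z\phi$ are continuous across the interfaces, and
\[
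\bu\cdot\ez|_{z=0,-H}=0,\qquad \phi|_{z=0}=C_0,\qquad \phi|_{z=-H}=C_1,\qquad \phi|_{t=0}=\phi_0,
\]
with constants $C_0,C_1$. We write $\phi_c(z)$ for the conduction profile, that is, the continuous piecewise linear function with these boundary values for which $bD\phi_c'$ is constant.

\subsection{Weak formulation}
We denote the $L^p$ norm by $\|\cdot\|_p$, the $L^{p,q}$ norm by $\|\cdot\|_{p,q}$, and the $L^2$ product by $(\cdot,\cdot)$. Let $V=H^1_0(\Omega)$, with $\|v\|_V=\|\sqrt{bD}\na v\|_2$. Let $\mathbf H$ be the space of $L^2$ vector fields orthogonal to $\na H^1(\Omega)$. For $\phi\in L^2$ there is a unique field $\cT\phi\in\mathbf H$ of the form $-K(\na P+\phi\ez)$, $P\in H^1(\Omega)$. Note that $\cT\phi_c=0$. As in \cite{CNW}, put $\cL=-\dv(bD\na)$ and
\[
W=\{v\in V:\ \na_xv\in H^1(\Omega),\ bD\pa_zv\in H^1(\Omega)\}.
\]
We use two known elliptic facts. By \cite{DL} (see \cite[Section 2.2]{CNW}),
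\begin{equation}\label{CZ}
\|\cT\phi\|_p\le C_p\|\phi\|_p,\qquad 2\le p<\infty .
\end{equation}
By \cite[Lemmas 2.2 and 2.3]{CNW}, $W$ is the domain of $\cL$ in $L^2$, and $\|\na v\|_6\le C\|v\|_W\le C\|\cL v\|_2$. Hence
\begin{equation}\label{ell}
\|\na v\|_3\le C\|v\|_V^{1/2}\|\cL v\|_2^{1/2},\qquad v\in W.
\end{equation}

\begin{definition}\label{def}
A weak solution with datum $\phi_0\in L^2$ is a weakly continuous map $\phi:[0,\infty)\to L^2$ such that $\phi-\phi_c\in L^2(0,T;V)$ for all $T$ and, with $\bu=\cT\phi$,
\[
(b\phi(t),v)+\int_0^t\big[(bD\na\phi,\na v)+(\bu\cdot\na\phi,v)\big]\,ds=(b\phi_0,v),\qquad v\in V,\ t\ge0 .
\]
\end{definition}

\begin{remark}
The definition in \cite{CNW} also asks for a time derivative in $L^2(0,T;V^*)$. We omit this, since the Galerkin estimates give only $L^{4/3}(0,T;V^*)$ when $d=3$. The non-unique solutions of section 5 do satisfy $b\pa_t\phi\in L^2(0,T;V^*)$.
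\end{remark}

\subsection{The linear problem}
The operator $\mathcal A=b^{-1}\cL$ is self-adjoint and positive on $L^2(b\,d\bx)$. It has domain $W$, form domain $V$, and compact inverse. Its eigenfunctions are orthogonal both in $L^2(b\,d\bx)$ and in $V$, and we use them in all Galerkin approximations. Then $\mathcal Av_n$ is a legitimate test function, which removes the obstacle to variable porosity noted in \cite[Remark 4.2]{CNW}.

Let $\bu\in L^\infty(0,T;\mathbf H)\cap L^2(0,T;L^4)$ and $\mathbf f\in L^2(0,T;L^2)$. We consider solutions $v\in C_w([0,T];L^2)\cap L^2(0,T;H^1)$, with constant boundary values $c_0,c_1$, of
\begin{equation}\label{lin}
b\pa_tv+\bu\cdot\na v+\cL v=-\dv\mathbf f\quad\text{in }V^*.
\end{equation}
The next lemma adapts standard arguments; compare \cite{BCC,Na}.

\begin{lemma}\label{lem-lin}
{\rm(i)} If $\mathbf f=0$, then $\|v(t)\|_\infty\le\max(\|v(0)\|_\infty,|c_0|,|c_1|)$.

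{\rm(ii)} If $c_0=c_1=0$, there is exactly one solution for each $v(0)\in L^2$. It lies in $C([0,T];L^2)$, and
\begin{equation}\label{en}
\tfrac12\|\sqrt b\,v(t)\|_2^2+\int_0^t\|v\|_V^2=\tfrac12\|\sqrt b\,v(0)\|_2^2+\int_0^t(\mathbf f,\na v).
\end{equation}

{\rm(iii)} Let $S_\bu(t)$ be the solution operator for $\mathbf f=0$, $c_0=c_1=0$. Then, with $C$ independent of $\bu$ and $T$,
\begin{equation}\label{nash}
\|S_\bu(t)v_0\|_q\le Ct^{-\frac d2(\frac1p-\frac1q)}\|v_0\|_p,\qquad 2\le p\le q\le\infty,
\end{equation}
and for $d=3$,
\begin{equation}\label{weakL3}
\|S_\bu(t)v_0\|_{3,\infty}+t^{1/8}\|S_\bu(t)v_0\|_4\le C\|v_0\|_{3,\infty}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta\in C^2(\R)$ have bounded first and second derivatives, with $\beta'(c_0)=\beta'(c_1)=0$. Mollify \eqref{lin} in time and test with $\beta'(v_\delta)$, where $v_\delta$ is the mollification of $v$. We can let $\delta\to0$ because $\bu\cdot\na v\in L^1$ and $\beta'$ is bounded. Since $(\bu,\na\beta(v))=0$, the function $\int b\beta(v(t))$ agrees for a.e.\ $t$ with an absolutely continuous function $I$, and
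\[
I'=\int_\Omega\beta''(v)\big(\mathbf f\cdot\na v-bD|\na v|^2\big).
\]
They agree in fact at every $t_0\in[0,T]$. To see this, replace $v(t)$ for $t<t_0$ by $\tilde v(t_0-t)$, where $b\pa_t\tilde v+\cL\tilde v=0$, $\tilde v(0)=v(t_0)$, and the boundary values are unchanged. The new function solves \eqref{lin} with $\bu=0$ and $\mathbf f=2bD\na v$ for $t<t_0$, and it is strongly continuous from the left at $t_0$. The preceding argument, applied to it, identifies $I(t_0)$.

A convex $\beta\geq0$ vanishing exactly on an interval $[-M,M]$ gives (i). Letting $\beta(v)\uparrow v^2/2$ with $0\le\beta''\le1$ gives \eqref{en}, and hence uniqueness and strong continuity. Existence follows from the Galerkin method.

For (iii) we may take $v_0$ bounded, so that $\beta(v)=|v|^p$, $p\geq2$, is allowed. Take all norms with respect to $b\,d\bx$. Then $\frac d{dt}\|v\|_p^p\le-c\|\na|v|^{p/2}\|_2^2$, with $c$ independent of $p$. Nash's inequality $\|w\|_2^{2+4/d}\le C\|\na w\|_2^2\|w\|_1^{4/d}$ on $V$ yields
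\[
\|v(t)\|_p\le\big(C/(t-s)\big)^{d/(2p)}\|v(s)\|_{p/2},\qquad p\ge4,\ s<t.
\]
Iterating over $p=2^k$ with time steps $2^{-k}t$ gives $\|v(t)\|_\infty\le Ct^{-d/4}\|v_0\|_2$. Now \eqref{nash} and the first bound in \eqref{weakL3} follow by interpolation. For the second, split $v_0$ at the height $t^{-1/2}\|v_0\|_{3,\infty}$, and apply \eqref{nash} with $p=2$ to the large part and $p=4$ to the small part.
\end{proof}

\section{Global Existence of Weak Solutions}
\begin{theorem}\label{th-ex}
Let $d=2,3$. Every $\phi_0\in L^2$ has a weak solution. Every weak solution belongs to $C([0,\infty);L^2)$, satisfies the energy equality \eqref{en} with $v=\phi-\phi_c$ and $\mathbf f=\phi_c\bu$, and obeys
\begin{equation}\label{split}
\|\phi(t)-S_\bu(t)\phi_0\|_\infty\le\max(|C_0|,|C_1|).
\end{equation}
If $\phi^n$ are weak solutions and $\phi^n(0)\to\phi_0$ in $L^2$, then a subsequence converges, weakly in $L^2$ at every time, to a weak solution with datum $\phi_0$.
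\end{theorem}

\begin{proof}
The second assertion follows from Lemma \ref{lem-lin}(ii) applied to $\phi-\phi_c$, and (i) applied to $\phi-S_\bu\phi_0$.

Let $\phi^n=\phi_c+\psi^n$ be either the Galerkin approximations or the given sequence. The energy equality, \eqref{CZ} and Gronwall's inequality bound $\psi^n$ in $L^\infty(0,T;L^2)\cap L^2(0,T;V)$. Hence $\|\phi^n\cT\phi^n\|_2\le C\|\phi^n\|_4^2$ is bounded in $L^{4/3}(0,T)$. The Galerkin projections are orthogonal in $L^2(b\,d\bx)$ and in $V$, so in both cases $b\pa_t\psi^n$ is bounded in $L^{4/3}(0,T;V^*)$. Apply the Aubin-Lions and Arzel\`a-Ascoli theorems to the triple $V\subset L^2(b\,d\bx)\subset V^*$. For every $T$, a subsequence converges strongly in $L^2(0,T;L^2)$, weakly in $L^2(0,T;V)$, and in $C_w([0,T];L^2)$. This suffices to pass to the limit.
\end{proof}

\section{Regularity and Uniqueness}
\begin{theorem}\label{th-reg}
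Let $d=2,3$ and let $\phi$ be a weak solution.

{\rm(i)} If $\phi_0-\phi_c\in V$, then $\phi-\phi_c$ belongs to $\mathcal E=C([0,T];V)\cap L^2(0,T;W)\cap H^1(0,T;L^2)$ for all $T$. For any $\phi_0\in L^2$, both $\phi$ and $\bu$ are $C^\infty$ on each $\overline{\Omega_j}\times(0,\infty)$.

{\rm(ii)} There is $\va_0>0$, depending only on the medium, with the following property. Suppose that $d=2$, or that $d=3$ and
\begin{equation}\label{small}
\limsup_{M\to\infty}M\,|\{|\phi_0|>M\}|^{1/3}<\va_0 .
\end{equation}
Then every weak solution $\tilde\phi$ satisfies
\begin{equation}\label{stab}
\sup_{t\le T}\|\phi(t)-\tilde\phi(t)\|_2\le C(T,\phi_0)\|\phi_0-\tilde\phi(0)\|_2 .
\end{equation}
In particular $\phi$ is unique. Condition \eqref{small} holds if $\phi_0\in L^{3,q}$ with $q<\infty$.
\end{theorem}

\begin{proof}
\textbf{Uniqueness.} The difference $v=\phi-\tilde\phi$ solves \eqref{lin} with drift $\cT\tilde\phi$ and $\mathbf f=\phi\,\cT v$. For $d=2$ we have, as in \cite{CNW}, $\|\mathbf f\|_2\le C\|\phi\|_4\|v\|_2^{1/2}\|v\|_V^{1/2}$ with $\phi\in L^4(0,T;L^4)$. For $d=3$, cut $\phi_0$ at a large height. By \eqref{split}, \eqref{nash} and \eqref{weakL3}, $\phi$ is the sum of a function bounded by some $M$ and a function whose $L^{3,\infty}$ norm is at most $C\va_0$ at all times. By \eqref{CZ} and interpolation, $\cT$ is bounded on $L^{6,2}$, and $V\subset L^{6,2}$. H\"older's inequality in Lorentz spaces gives
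\[
\|\mathbf f\|_2\le CM\|v\|_2+C\va_0\|v\|_V .
\]
In both cases \eqref{en} and Gronwall's inequality yield \eqref{stab}, if $\va_0$ is small.

\textbf{Strong solutions.} Let $\bu\in L^\infty(0,T;\mathbf H\cap L^6)$, and consider $b\pa_tv+\bu\cdot\na v+\cL v=f$ with zero boundary values. Testing the Galerkin system with $\mathcal Av_n$ and using \eqref{ell}, we get
\[
\frac d{dt}\|v_n\|_V^2+\|\sqrt b\,\mathcal Av_n\|_2^2\le C\|\bu\|_6^4\|v_n\|_V^2+C\|f\|_2^2 .
\]
By the uniqueness in Lemma \ref{lem-lin}, the solution therefore satisfies
\begin{equation}\label{maxreg}
\|v\|_{\mathcal E}\le C\big(\|v(0)\|_V+\|f\|_{L^2(0,T;L^2)}\big).
\end{equation}
If $\phi_0-\phi_c\in V$, then $\bu\in L^\infty(0,T;L^6)$ by \eqref{split}, \eqref{nash} and \eqref{CZ}. So \eqref{maxreg} applies to $\psi=\phi-\phi_c$, with $f=-\bu\cdot\na\phi_c$. For any weak solution $\psi(t)\in V$ for a.e.\ $t$, so $\psi\in\mathcal E$ locally in $t>0$.

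\textbf{Tangential regularity.} All bounds below are local in $t>0$. Let $\pa^\gamma$ denote derivatives in $(x,t)$; they commute with $\cT$ and $\cL$. Assume that $\pa^\gamma\psi\in\mathcal E$ for $|\gamma|\le k$. Let $v$ be a difference quotient, in $t$ or $x_i$, of $\pa^\gamma\psi$ with $|\gamma|=k$. Then $v$ is bounded in $L^2_tL^2$ and solves the linear equation above. One term of its source is $-\cT v\cdot\na\phi$, with $\phi$ translated. Its $L^2$ norm is at most $C\|v\|_V\|\na\phi\|_3$, and $\|\na\phi\|_3\in L^2_t$. The other terms have the form $\cT\psi_1\cdot\na\psi_2$ with $\psi_1,\psi_2$ bounded in $\mathcal E$, so they are bounded in $L^2_tL^2$. After a cutoff in time, \eqref{maxreg} and Gronwall's inequality bound $v$ in $\mathcal E$. By induction, $\pa^\gamma\psi\in\mathcal E$ for all $\gamma$.

\textbf{Vertical regularity.} Assume that all $\pa^\gamma\phi$ lie in $L^\infty_tH^m(\Omega_j)$; we have just shown this for $m=2$. Write $\bu=(u',u_d)$. In $\Omega_j$ we have $\pa_zu_d=-\dv_xu'$ and $\pa_zu'=\na_x(u_d+K_j\phi)$. Since all $\pa^\gamma\bu$ lie in $L^\infty_tL^2$, these identities place them in $L^\infty_tH^m(\Omega_j)$. The last equation of \eqref{sys} then gives $\pa_z^2\pa^\gamma\phi\in L^\infty_tH^{m-1}(\Omega_j)$, which advances $m$ to $m+1$.
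\end{proof}

\section{Three-dimensional Non-uniqueness}
\begin{theorem}\label{th-main}
There are $\lm>1$ and $F\in C^\infty(\R^3\setminus\{0\})$, with $\lm F(\lm\bx)=F(\bx)$ and hence $|F|\le C/|\bx|$, such that the following holds for every three-dimensional layered medium and all $C_0,C_1$. Let the closed ball $\{|\bx-\bx_*|\le r\}$, $0<r<L/2$, lie in a layer $\Omega_j$, and let
\begin{equation}\label{datum}
\phi_0=\frac{b_jD_j}{K_j}F(\bx-\bx_*)\mathbf 1_{\{|\bx-\bx_*|<r\}}+f,\qquad f\in L^3(\Omega).
\end{equation}
Then $\phi_0\in L^{3,\infty}(\Omega)$ has a continuum of distinct weak solutions. All of them satisfy $b\pa_t\phi\in L^2(0,T;V^*)$ for every $T$.
\end{theorem}

\begin{corollary}\label{cor}
Let $d=3$, $p\ge2$ and $s\ge0$. Weak solutions are unique for all data in $L^p$ if and only if $p\ge3$, for all data in $L^{3,q}$ if and only if $q<\infty$, and for all data in $H^s$ if and only if $s\ge1/2$. For $2\le p<3$, the data with a continuum of weak solutions are dense in $L^p$, while the data with a unique weak solution are residual.
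\end{corollary}

The function $F$ is a sum of rescaled copies of one wide, flat, unstably stratified cell. Left alone, a cell diffuses with almost no motion and leaves almost no dipole moment. If a small dipole is placed at its center, it convects and leaves a dipole which is large enough to set off the next larger cell. We prove this on $\R^3$ in sections 5.1--5.4, and return to $\Omega$ in section 5.5.

\subsection{The datum and the background flow}
On $\R^3$, with $b=D=K=1$, the system is
\begin{equation}\label{R3}
\pa_t\phi+\dv(\phi\,\cR\phi)=\Delta\phi .
\end{equation}
Here $\cR$ is the Fourier multiplier with symbol $\rr(\xi)=(\xi_3\xi',-|\xi'|^2)/|\xi|^2$, where $\xi=(\xi',\xi_3)$. It is bounded on $L^p$ for $1<p<\infty$, its components are self-adjoint, and $\dv\cR f=0$. We have $|\rr|=|\xi'|/|\xi|\le1$ and $r_3=-|\rr|^2$, so that
\begin{equation}\label{sign}
\int f\,\cR_3f=-\|\cR f\|_2^2 .
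\end{equation}
Equation \eqref{R3} is invariant under $\phi\mapsto\phi^\sharp$, where $\phi^\sharp(\bx,t)=\lm\phi(\lm\bx,\lm^2t)$.

Fix a radial Schwartz function $\chi$ such that $\hat\chi\ge0$ is supported in the unit ball, $\hat\chi(0)>0$ and $\chi(0)=1$. Our convention is $f=\int\hat fe^{i\bx\cdot\xi}d\xi$, so $\widehat{f_1f_2}=\hat f_1*\hat f_2$. Fix also $\zeta\in C_c^\infty(\R^3)$ with $\zeta(0)=1$. There is one large parameter $R$, and we set
\begin{equation}\label{par}
Q=e^{R^{3/4}},\qquad N=Q^{60},\qquad \lm^3=e^RQ^{-12},\qquad \tau=\lm^{-3/2},\qquad \Sigma(t)=R(1-e^{-t}).
\end{equation}
Until section 5.5, the constants $c,C>0$ depend only on $\chi$ and $\zeta$, and $R$ is sufficiently large. We write
\[
X\lesssim Y\ \text{ if }\ X\le R^CY,\qquad\qquad X\preceq Y\ \text{ if }\ X\le Q^CY .
\]
Any power of $R$ is negligible against a positive power of $Q$, and any power of $Q$ against a positive power of $\lm$. With $\omega(\xi)=(1+|\xi|/R)^2$, we use the norms
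\[
\|f\|_A=\int(1+|\xi|)^3|\hat f|\,d\xi,\qquad \|f\|_*=\|\hat f/\omega\|_\infty .
\]
The first is an algebra norm which controls $\|f\|_\infty$ and $\|\na f\|_\infty$. Moreover,
\begin{equation}\label{prod}
\|f_1f_2\|_*\le\|f_2\|_*\int\omega|\hat f_1|,\qquad |(f_1,f_2)|\le C\|f_1\|_A\|f_2\|_* .
\end{equation}

The cell and its heat flow are
\[
G_0=R\,\chi(x/N,z/Q^4)\sin z,\qquad G(t)=e^{t\Delta}G_0 .
\]
Thus $\hat G_0=\frac R{2i}[\nu(\xi-\ez)-\nu(\xi+\ez)]$, where $\nu$ is an even probability density supported in $\{|\xi'|\le N^{-1},\ |\xi|\le Q^{-4}\}$. On the support of $\hat G$ we have $|\rr|\le2/N$. Hence, for $t\ge0$,
\begin{equation}\label{G}
\begin{aligned}
\|G\|_A+N\|\na_xG\|_A+N\|\cR G\|_A+N^2\|\cR_3G\|_A&\le CRe^{-t/2},\\
\|G\|_2+N\|\cR G\|_2+N^2\|\cR_3G\|_2&\le CRNQ^2e^{-t/2}.
\end{aligned}
\end{equation}
Let $\kappa=\int_0^\infty\|\cR G\|_2^2\,dt\lesssim Q^4$ and $h=-\pa_z\chi/\int\chi$, and put
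\[
g=G_0+\kappa N^{-4}h(\cdot/N).
\]
Then $\int h=\int g=0$, $\int\bx h=\ez$ and $\int\bx g=\kappa\ez$. With $g_i=\lm^ig(\lm^i\cdot)$ and $h_i=\lm^ih(\lm^i\cdot)$, define
\[
F=\sum_{i\in\mathbb Z}g_i,\qquad F_{J,s}=\sum_{i<J}g_i-s\,h_J\quad(J\ge1,\ 0\le s\le1),\qquad F_{\infty,s}=F .
\]
Since $g$ and $h$ are Schwartz functions bounded by $Q^C(1+|\bx|)^{-10}$, $F$ is smooth away from $0$, and $|F_{J,s}|\preceq1/|\bx|$ uniformly in $J$ and $s$. For finite $J$ the function $F_{J,s}$ is bounded.

We first solve \eqref{R3} when the cells $i\ge1$ are absent. This solution varies so slowly in $x$ that the instability is not excited. The use of horizontal analyticity for large, slowly varying data goes back to Chemin, Gallagher and Paicu \cite{CGP}, and the norm in the proof is a variant of that of Lei and Lin \cite{LL}.

\begin{lemma}\label{lem-B}
There is a solution $B\in L^\infty(0,R;L^4)$ of \eqref{R3} with datum $F_{1,0}$ such that, for $0\le t\le R$,
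\begin{equation}\label{B}
\|B\|_A\le CR,\qquad \|B-G\|_A+\|\cR B\|_A\lesssim N^{-1},\qquad \|\cR_3B\|_A\lesssim N^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $[f]=\int(1+|\xi|)^3\big(1+(|\xi|+N^{-1})^{-1}\big)|\hat f|$. Since $|\rr|\le(|\xi'|+N^{-1})/(|\xi|+N^{-1})$,
\begin{equation}\label{band}
\|\cR f\|_A\le\min(1,2n/N)[f]\le\sqrt{2n/N}\,[f]\quad\text{if }\operatorname{supp}\hat f\subset\{|\xi'|\le n/N\}.
\end{equation}
Also $[e^{t\Delta}\dv\mathbf f]\le(1+t^{-1/2})\|\mathbf f\|_A\le2\sqrt{R/t}\,\|\mathbf f\|_A$ for $t\le R$. We have $\|F_{1,0}-G_0\|_A\le C\kappa N^{-4}+CR/\lm\le N^{-3}$, and so $a:=[F_{1,0}]\le CR$. Define
\[
B_1=e^{t\Delta}F_{1,0},\qquad B_n=-\sum_{i=1}^{n-1}\int_0^te^{(t-s)\Delta}\dv(B_{n-i}\cR B_i)\,ds .
\]
Then $\hat B_n$ is supported in $\{|\xi'|\le n/N\}$. Since $\int_0^t(t-s)^{-1/2}s^{(n-2)/2}ds\le Cn^{-1/2}t^{(n-1)/2}$, induction using the last bound in \eqref{band} gives
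\[
[B_n(t)]\le c_na^n\big(C\sqrt{Rt/N}\big)^{n-1},\qquad c_1=1,\quad c_n=\sum_{i=1}^{n-1}c_ic_{n-i}\le4^n .
\]
Hence $\sum_{n\ge3}n[B_n]\lesssim N^{-1}$. The first bound in \eqref{band} gives $[B_2]\lesssim N^{-1}$ as well. So $B=\sum B_n$ solves \eqref{R3}, with $\|B-G\|_A\lesssim N^{-1}$ and, by \eqref{band}, $\|\cR(B-G)\|_A\lesssim N^{-2}$. With \eqref{G} this proves \eqref{B}. Finally, $B$ is the bounded mild solution of a linear equation with the bounded drift $\cR B$ and a datum in $L^4\cap L^\infty$. Thus $B\in L^\infty(0,R;L^4)$.
\end{proof}

\subsection{The small scales act as a dipole}
We call $\phi$ \emph{admissible} if it solves \eqref{R3} on $\R^3\times(0,\infty)$ in the sense of distributions, with datum $F_{J,s}$ for some $1\le J\le\infty$ and $s\in[0,1]$, and if $\sup_{t>0}t^{1/8}\|\phi(t)\|_4<\infty$. The size of this supremum will not enter any estimate. Such a $\phi$ is a mild solution. Since $L^4$ is subcritical, $\phi$ and $\cR\phi$ are smooth and bounded for $t$ in compact subsets of $(0,\infty)$. If $\phi$ is admissible, so is $\phi^\sharp$, with $J+1$ in place of $J$.

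Let $\phi$ be admissible and put $\theta=\phi-B$. On $[0,R]$,
\begin{equation}\label{theta}
\pa_t\theta-\Delta\theta=-\cR\phi\cdot\na\theta-\cR\theta\cdot\na B=-\dv(\theta\cR\theta+\theta\cR B+B\cR\theta).
\end{equation}
The datum $\theta_0=\sum_{1\le i<J}g_i-sh_J$ has mean zero. Summing geometric series, we find for $1\le p\le2$ and $k=1,2$ that
\begin{equation}\label{theta0}
\|\theta_0\|_p\preceq\lm^{1-3/p},\qquad \big\||\bx|^k\theta_0\big\|_1\preceq\lm^{-2-k},\qquad \big\||\bx|\theta_0\big\|_2\preceq\lm^{-3/2}.
\end{equation}
The flux $\theta\cR\phi+B\cR\theta$ is $O(t^{-1/4})$ in $L^2$, so $\theta\in C([0,R];L^2)\cap L^2(0,R;H^1)$. The flux is then $O(t^{-1/8})$ in $L^{4/3}$, so Duhamel's formula gives $\theta\in C([0,R];L^{4/3})$. Repeating this step gives $\theta\in C([0,R];L^1)$. These facts justify the computations below. Define the normalized dipole moment
\begin{equation}\label{m}
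\mm=\mm(\phi)=\lm^3\Big(\int\bx\,\theta_0\,d\bx+\int_0^\tau\!\!\int\theta\,\cR\theta\,d\bx\,dt\Big)\in\R^3 .
\end{equation}

\begin{lemma}\label{lem-dip}
For every admissible $\phi$ we have $|\mm|\preceq1$, and
\begin{gather}
\|\theta(t)\|_2\preceq\lm^{-1/2}(1+\lm^2t)^{-5/8},\qquad 0\le t\le1/R,\label{decay}\\
\big|\hat\theta(\xi,\tau)+i(2\pi\lm)^{-3}\mm\cdot\xi\big|\preceq\lm^{-7/2}(1+|\xi|)^2 .\label{dip}
\end{gather}
\end{lemma}

\begin{proof}
\textbf{Decay.} The term $\cR\phi\cdot\na\theta$ drops out of $L^p$ estimates, and $\|\na B\|_\infty\le CR$. Thus, for $t\le1/R$,
\[
\|\theta(t)\|_{12/11}\preceq\lm^{-7/4},\qquad \|\theta(t)\|_2+\|\na\theta\|_{L^2(0,1/R;L^2)}\preceq\lm^{-1/2}.
\]
We apply Schonbek's Fourier splitting \cite{Sc} to $\frac d{dt}\|\theta\|_2^2+2\|\na\theta\|_2^2\le CR\|\theta\|_2^2$. Since $R\le1/t$, it gives
\begin{equation}\label{FS}
\frac d{dt}\big(t^8\|\theta\|_2^2\big)\le Ct^7\int_{|\xi|^2\le C/t}|\hat\theta|^2d\xi,\qquad t\le1/R .
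\end{equation}
By the H\"older and Hausdorff-Young inequalities, the integral is at most $Ct^{-5/4}\|\theta\|_{12/11}^2$. This proves \eqref{decay}. Consequently
\begin{equation}\label{L2L2}
\int_0^{1/R}\|\theta\|_2^2\preceq\lm^{-3},\qquad \int_\tau^{1/R}\|\theta\|_2^2\preceq\lm^{-3-1/8},\qquad \int_0^\tau\|\theta\|_2\preceq\lm^{-9/4},
\end{equation}
and $|\mm|\preceq1$.

\textbf{Localization.} On any time interval, the Gagliardo-Nirenberg inequality gives
\begin{equation}\label{GN}
\int\|v\,\cR v\|_2\,dt\le C\int\|v\|_4^2\,dt\le C\|v\|_{L^2_tL^2}^{1/2}\|\na v\|_{L^2_tL^2}^{3/2}.
\end{equation}
So $\int_0^\tau\|\theta\cR\theta\|_2\preceq\lm^{-3/2}$. Let $w=\min(1,|\bx|)$. Testing \eqref{theta} with $w^2\theta$, we get
\[
\tfrac12\tfrac d{dt}\|w\theta\|_2^2\le\|\theta\|_2^2+\|w\theta\|_2\big(\|\theta\cR\theta\|_2+CR\|\theta\|_2\big).
\]
By \eqref{theta0} and \eqref{L2L2}, $\|w\theta\|_2\preceq\lm^{-3/2}$ on $[0,\tau]$. Therefore
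\begin{equation}\label{loc}
\int_0^\tau\!\!\int w\,|\theta\cR\theta|\preceq\lm^{-15/4}.
\end{equation}

\textbf{Expansion.} By Duhamel's formula,
\[
\|\hat\theta(t)\|_\infty\le\|\theta_0\|_1+C\int_0^t(t-s)^{-1/2}\big(\|\theta\|_2^2+R\|\hat\theta\|_\infty\big)ds .
\]
Here $\|\theta(s)\|_2^2\preceq\lm^{-2}s^{-1/2}$, and $R\sqrt\tau$ is small. Thus $\|\hat\theta\|_\infty\preceq\lm^{-2}$ on $[0,\tau]$. Now integrate the Fourier transform of \eqref{theta} over $[0,\tau]$. The terms $\Delta\theta$ and $\dv(\theta\cR B+B\cR\theta)$ contribute $\preceq\tau\lm^{-2}(1+|\xi|)^2$. In the transform of $\theta\cR\theta$ we replace $e^{-i\bx\cdot\xi}$ by $1$, using $|e^{-i\bx\cdot\xi}-1|\le2(1+|\xi|)w$ and \eqref{loc}. In $\hat\theta_0$ we replace it by $1-i\bx\cdot\xi$, using \eqref{theta0}. This gives \eqref{dip}.
\end{proof}

By \eqref{dip} and Parseval's identity, $\mm$ can be read off from a local observation:
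\begin{equation}\label{obs}
|\mathbf M(\phi)-\mm(\phi)|\preceq\lm^{-1/2},\qquad\text{where}\quad \mathbf M(\phi)=\lm^3\int(\phi-B)(\bx,\tau)\,\bx\,\zeta(\bx)\,d\bx .
\end{equation}

\subsection{Amplification}
Put $\va=\lm^{-3}(|\mm|+\lm^{-1/9})$. We show that the cell amplifies the dipole by the factor $e^{\Sigma(t)}$, up to powers of $Q$.

\begin{lemma}\label{lem-up}
For every admissible $\phi$,
\begin{align}
\|\theta(t)\|_2&\lesssim\va e^{\Sigma(t)},&&1/R\le t\le R,\label{up2}\\
e^{-\Sigma(t)}\|\theta(t)\|_*+\int_\tau^te^{-\Sigma}\|\theta\|_2^2\,ds&\lesssim\va+\va^2e^{\Sigma(t)},&&\tau\le t\le R.\label{upstar}
\end{align}
The integral alone is $\lesssim\lm^{-3-1/9}+\va^2e^{\Sigma(t)}$.
\end{lemma}

\begin{proof}
Let $\sigma(t)=\int|\xi|\,\omega|\hat B|\ge\|\na B\|_\infty$. The formula for $\hat G_0$ and \eqref{B} give $\sigma\le(R+C)e^{-t}+R^{-1}$ on $[0,R]$. Hence
\begin{equation}\label{rate}
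\int_s^t\sigma\le\Sigma(t)-\Sigma(s)+C,\qquad 0\le s\le t\le R.
\end{equation}
Let $y=\|\theta\|_*$, so that $y(\tau)\lesssim\va$ by \eqref{dip}. Duhamel's formula, \eqref{prod} and $|\xi|\le R\omega$ give
\[
y(t)\le a(t)+\int_\tau^t\sigma y,\qquad
a(t)=y(\tau)+R\int_\tau^t\|\theta\|_2^2+\int_\tau^t(t-s)^{-1/2}\|\cR B\|_A\,y\,ds .
\]
By Gronwall's inequality and \eqref{rate}, $\sup_{[\tau,t]}e^{-\Sigma}y\le CR\sup_{[\tau,t]}e^{-\Sigma}a$. Since $\|\cR B\|_A\lesssim N^{-1}$, the last term of $a$ can be absorbed. We obtain
\begin{equation}\label{star}
e^{-\Sigma(t)}y(t)\lesssim\va+\int_\tau^te^{-\Sigma}\|\theta\|_2^2\,ds .
\end{equation}
By \eqref{L2L2}, it follows that $y\lesssim\va$ on $[\tau,1/R]$. There the right side of \eqref{FS} is at most $Ct^{7/2}y^2$. Integrating \eqref{FS} from $\tau$ to $1/R$, and noting that $\tau^8\|\theta(\tau)\|_2^2\le\lm^{-12}\le\va^2$, we get $\|\theta(1/R)\|_2\lesssim\va$. Since $\frac d{dt}\|\theta\|_2\le\sigma\|\theta\|_2$, \eqref{up2} follows from \eqref{rate}. The bound on the integral follows from \eqref{up2} and \eqref{L2L2}, and then \eqref{star} gives \eqref{upstar}.
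\end{proof}

\begin{lemma}\label{lem-low}
If $\phi$ is admissible and $|\mm|\ge\frac12Q^{-13}$, then $\int_0^R\|\cR\theta\|_2^2\,dt\ge R^{-2}Q^{-12}$.
\end{lemma}

\begin{proof}
By \eqref{par}, $\va e^{\Sigma(1)}\preceq e^{-R/e}$ and $\va e^{\Sigma(\log R)}\ge(2eQ)^{-1}$. So there is $t_*\in(1,\log R)$ with $\va e^{\Sigma(t_*)}=Q^{-2}$. We work on $[\tau,t_*]$.

\textbf{Reduction to a lattice.} Let $k=R^{1/3}$ and $n_1=\lceil R^{1/6}\rceil$. Write $\mm=(m',m_3)$, and choose a unit vector $e'\in\R^2$ with $m'\cdot e'=|m'|$. For $n\in\mathbb Z$ put
\[
\xi^n=(ke',n),\qquad a_n=|\rr(\xi^n)|^2=\frac{k^2}{k^2+n^2},\qquad y_n(t)=i(2\pi)^3\int\hat\theta(\xi,t)\rho(\xi-\xi^n)\,d\xi,
\]
where $\rho(\xi)=Q^6\hat\chi(Q^2\xi)$. Equation \eqref{theta} reads
\[
\pa_t\hat\theta=-|\xi|^2\hat\theta+\widehat{\pa_zG}*(|\rr|^2\hat\theta)-\hat E,
\]
where $E=\cR\theta\cdot(\na B-\pa_zG\,\ez)+\dv(\theta\cR B+\theta\cR\theta)$. By \eqref{G} and \eqref{B}, $|\hat E|\lesssim(1+|\xi|)^3(N^{-1}\|\theta\|_*+\|\theta\|_2^2)$. We average against $\rho(\xi-\xi^n)$ and make three replacements. First, $\widehat{\pa_zG}$ is replaced by $\frac12Re^{-t}[\nu(\cdot-\ez)+\nu(\cdot+\ez)]$; the difference is supported in $|\xi|\le2$ and has $L^1$ norm $\lesssim Q^{-4}$. Second, $\rho*\nu$ is replaced by $\rho$; the difference has $L^1$ norm at most $Q^{-4}\|\na\rho\|_1\le CQ^{-2}$. Third, $|\xi|^2$ and $|\rr|^2$ are frozen at the centers of the balls $|\xi-\xi^n|\le Q^{-2}$. The result is
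\begin{equation}\label{lat}
y_n'=-(k^2+n^2)y_n+\tfrac12Re^{-t}(a_{n-1}y_{n-1}+a_{n+1}y_{n+1})+\delta_n,
\end{equation}
with $|\delta_n|\lesssim(1+|n|)^3(Q^{-2}\|\theta\|_*+\|\theta\|_2^2)$.

Let $\bar y$ solve \eqref{lat} with $\delta_n=0$ and $\bar y_n(\tau)=\lm^{-3}(k|m'|+m_3n)$. By \eqref{dip}, $|y_n(\tau)-\bar y_n(\tau)|\preceq\lm^{-7/2}(1+|n|)^2$. In the norm $\sup_n|y_n|/(R+|n|)^3$, the diagonal part of \eqref{lat} generates contractions, and the coupling has norm at most $(1+R^{-1})^3Re^{-t}$. So the propagator from $s$ to $t$ has norm at most $Ce^{\Sigma(t)-\Sigma(s)}$. Lemma \ref{lem-up} now gives, for $|n|\le n_1$,
\begin{equation}\label{laterr}
|y_n-\bar y_n|\lesssim e^{\Sigma}\big(\lm^{-3-1/9}+Q^{-2}\va+\va^2e^{\Sigma}\big)\lesssim Q^{-2}\va e^{\Sigma}.
\end{equation}

\textbf{Growth on the lattice.} We have $\bar y=\lm^{-3}(k|m'|v^0+m_3v^1)$, where $v^0,v^1$ solve the homogeneous system with $v_n^0(\tau)=1$ and $v^1_n(\tau)=n$. The coupling is nonnegative and symmetric under $n\mapsto-n$. Thus $v^0$ is even and nonnegative. The sequence $v^1$ is odd, so $v^1_0=0$, its equations close on $n\ge1$, and $v^1_n\ge0$ there. For $v=v^0$ or $v^1$, let $\Lambda=\sum_{n=1}^{n_1-1}v_n\sin(\pi n/n_1)$. Dropping the nonnegative terms containing $v_0$ and $v_{n_1}$, we find
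\[
\Lambda'\ge\big(Re^{-t}a_{n_1}\cos(\pi/n_1)-k^2-n_1^2\big)\Lambda\ge\big(Re^{-t}-CR^{2/3}\big)\Lambda .
\]
Since $\Lambda(\tau)\ge1$ and $t\le\log R$,
\[
\max_{0<n<n_1}v_n(t)\ge e^{\Sigma(t)-CR^{2/3}\log R}\ge Q^{-1}e^{\Sigma(t)} .
\]
Now $\max(|\bar y_n|,|\bar y_{-n}|)$ dominates both the even and the odd part of $\bar y$ at $n$, and $\va\le2\lm^{-3}|\mm|$. With \eqref{laterr} we conclude that $\max_{|n|<n_1}|y_n|\ge cQ^{-1}\va e^{\Sigma}$.

For $|n|<n_1$ we have $|\rr|\ge1/2$ on the support of $\rho(\cdot-\xi^n)$. So $|y_n|\le C\|\rho\|_2\|\cR\theta\|_2\le CQ^3\|\cR\theta\|_2$. Therefore $\|\cR\theta\|_2\ge cQ^{-6}$ on $[t_*-1/R,t_*]$, and the lemma follows.
\end{proof}

\subsection{Two stable states}
The following lemma is the heart of the proof.

\begin{lemma}\label{lem-switch}
Let $\phi$ be admissible.

{\rm(i)} If $|\mm(\phi)|\le2Q^{-25}$, then $|\mm(\phi^\sharp)|\le\frac12Q^{-25}$.

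{\rm(ii)} If $|\mm(\phi)|\ge\frac12Q^{-13}$, then $|\mm(\phi^\sharp)|\ge2Q^{-13}$.
\end{lemma}

\begin{proof}
\textbf{The outgoing dipole.} Let $B^\flat(\bx,t)=\lm^{-1}B(\bx/\lm,t/\lm^2)$. This is the flow of the cells $i\le-1$, and $\|B^\flat\|_A\le CR/\lm$. Put
\[
T=\lm^2\tau=\lm^{1/2},\qquad \Theta=\phi-B^\flat,\qquad Z=\Theta-G .
\]
Space-time norms in this proof are taken over $(0,T)$. Since $\Theta^\sharp=\phi^\sharp-B$, estimate \eqref{decay} for $\phi^\sharp$ gives $\|\Theta\|_2\preceq1$ on $[0,T]$. Rescaling \eqref{m} gives
\[
\mm(\phi^\sharp)=\int\bx\,(g+\theta_0)+\int_0^T\!\!\int\Theta\,\cR\Theta .
\]
By \eqref{sign} and the evenness of $\hat G$ in $\xi'$, we have $\int_0^\infty\!\int G\,\cR G=-\kappa\ez$. This cancels $\int\bx g$. By \eqref{G} and \eqref{theta0}, therefore,
\begin{equation}\label{out}
\Big|\mm(\phi^\sharp)-\int_0^T\!\!\int\big(Z\,\cR Z+2Z\,\cR G\big)\Big|\le\lm^{-2}.
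\end{equation}

\textbf{Estimates for $Z$.} We have
\begin{equation}\label{Z}
\pa_tZ+\cR\phi\cdot\na Z-\Delta Z=-S,\qquad S=\cR\phi\cdot\na G+\cR\Theta\cdot\na B^\flat=\dv(G\,\cR\phi+B^\flat\cR\Theta).
\end{equation}
The datum $Z(0)=\kappa N^{-4}h(\cdot/N)+\theta_0$ has norm at most $N^{-1}$ in $L^2$ and in $L^{6/5}\subset\dot H^{-1}$. By \eqref{B}, for $t\le R$,
\[
\|\cR B\cdot\na G\|_p\lesssim N^{-1}\|\na_xG_0\|_p+N^{-2}\|\pa_zG_0\|_p\lesssim N^{-2}(N^2Q^4)^{1/p}.
\]
The last quantity equals $Q^{-58}$ for $p=2$, and is less than $Q^{-16}$ for $p=6/5$.

We estimate $S$ in $L^2\cap\dot H^{-1}$. The term with $B^\flat$ is $\preceq\lm^{-1}$. For $t\ge R$, the term with $G$ is $\preceq e^{-t/2}$, as we see by writing $\phi=\Theta+B^\flat$. For $t\le R$ it is $\lesssim Q^{-16}+\|\cR\theta\|_2$, as we see by writing $\phi=B+\theta$. Let $Y=\int_0^R\|\cR\theta\|_2\,dt$. These bounds and the energy estimate for \eqref{Z} give
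\begin{equation}\label{Zen}
\int_0^T\big(\|S\|_2+\|S\|_{\dot H^{-1}}\big)dt+\|Z\|_{L^\infty_tL^2}+\|\na Z\|_{L^2_tL^2}\lesssim Q^{-16}+Y .
\end{equation}
On $[0,R]$ the function $Z-\theta=B-B^\flat-G$ solves \eqref{Z} with $B$ in place of $\phi$, and has datum $\kappa N^{-4}h(\cdot/N)$. Here $\|B-B^\flat\|_2=\|\Theta-\theta\|_2\preceq1$, by \eqref{decay} and \eqref{up2}. So the energy estimate also gives
\begin{equation}\label{ZB}
\|Z-\theta\|_2\lesssim Q^{-58}\qquad\text{on }[0,R].
\end{equation}

\textbf{The quiet state.} In case (i), $\va e^R\le3Q^{-13}$. By \eqref{decay} and Lemma \ref{lem-up}, $Y\lesssim Q^{-13}$, and $\|\theta\|_*\le1$ on $[\tau,R]$. Since $\|e^{t\Delta}v\|_{L^2_tL^2}\le\|v\|_{\dot H^{-1}}$, Duhamel's formula for \eqref{Z} gives
\[
\|Z\|_{L^2_tL^2}\le\|Z(0)\|_{\dot H^{-1}}+\int_0^T\big(\|S\|_{\dot H^{-1}}+\|Z\,\cR\phi\|_2\big)dt .
\]
Write $\phi=Z+G+B^\flat$, and note that $\int_0^T\|\cR(G+B^\flat)\|_\infty\le1$. By \eqref{GN} and \eqref{Zen},
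\[
\|Z\|_{L^2_tL^2}\lesssim Q^{-13}+Q^{-39/2}\|Z\|_{L^2_tL^2}^{1/2},\qquad\text{so}\qquad\|Z\|_{L^2_tL^2}\lesssim Q^{-13}.
\]
For $t\in[\tau,R]$, \eqref{prod}, \eqref{G} and \eqref{ZB} give
\[
\Big|\int Z\,\cR G\Big|\le C\|\theta\|_*\|\cR G\|_A+\|Z-\theta\|_2\|\cR G\|_2\lesssim Q^{-56}.
\]
The remaining times contribute $\preceq\tau+e^{-R/2}$ to the time integral of this quantity. Thus \eqref{out} yields $|\mm(\phi^\sharp)|\lesssim Q^{-26}$, which proves (i).

\textbf{The convecting state.} In case (ii), let $X=\|\cR Z\|_{L^2_tL^2}$. By Lemma \ref{lem-low} and \eqref{ZB}, $X\ge(2R)^{-1}Q^{-6}$ and $Y\lesssim X$. Hence $\|Z\|_{L^\infty_tL^2}\lesssim X$, by \eqref{Zen}. Also $\int_0^\infty\|\cR_3G\|_2\lesssim Q^{-58}$, by \eqref{G}. The third component of \eqref{out}, together with \eqref{sign}, now gives
\[
m_3(\phi^\sharp)\le-X^2+R^CQ^{-58}X+\lm^{-2}\le-\tfrac12X^2\le-2Q^{-13}.
\]
This proves (ii).
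\end{proof}

\subsection{Return to the layered medium}
We now fix $R$ so large that the preceding lemmas hold and that the error in \eqref{obs} is less than $\frac14Q^{-25}$. Constants may from here on depend on $R$, on the medium and on the data.

\begin{proof}[Proof of Theorem \ref{th-main}]
We multiply $t$ by $D_j$, $\phi$ by $K_j/(b_jD_j)$ and $\bu$ by $1/(b_jD_j)$, and translate. This reduces the proof to the case $\bx_*=0$ and $b_j=D_j=K_j=1$.

\textbf{Approximation.} For finite $J\ge1$ and $s\in[0,1]$, let $\phi_{J,s}$ be the weak solution in $\Omega$ with datum $F_{J,s}\mathbf 1_{\{|\bx|<r\}}+f\in L^3$. By Theorem \ref{th-reg} it is unique and depends continuously on $s$. These data are bounded in $L^{3,\infty}$, and they converge to $\phi_0$ in $L^2$ as $J\to\infty$, uniformly in $s$. By \eqref{split}, \eqref{weakL3} and \eqref{CZ},
\begin{equation}\label{L4}
\|\phi_{J,s}(t)\|_4+\|\cT\phi_{J,s}(t)\|_4\le C(1+t^{-1/8}).
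\end{equation}
For a function $\phi$ on $\Omega\times[0,\infty)$, let $\phi^{[n]}(\bx,t)=\lm^{-n}\phi(\lm^{-n}\bx,\lm^{-2n}t)$ for $|\bx|<r\lm^n$, extended by zero. Thus $(\phi^{[n]})^\sharp=\phi^{[n-1]}$. Put $M_n(\phi)=|\mathbf M(\phi^{[n]})|$.

\textbf{Blow-up limits.} Consider any sequence of triples $(n,J,s)$ with $n<J$ and $n\to\infty$. Along a subsequence, $s\to s'$ and $J-n\to J'\in\{1,2,\dots,\infty\}$. The data of $\varphi_n=\phi_{J,s}^{[n]}$ converge in $L^2_{\rm loc}$ to $F_{J',s'}$, because the rescalings of $f\in L^3$ tend to zero in $L^3_{\rm loc}$. Let $\mathbf v_n=(\cT\phi_{J,s})^{[n]}$. In the ball $|\bx|<r\lm^n$,
\[
\pa_t\varphi_n-\Delta\varphi_n=-\dv(\varphi_n\mathbf v_n),\qquad\dv\mathbf v_n=0,\qquad\operatorname{curl}(\mathbf v_n+\varphi_n\ez)=0 .
\]
By \eqref{L4}, $\|\varphi_n\|_4+\|\mathbf v_n\|_4\le C(\lm^{-n/4}+t^{-1/8})$. So the fluxes are bounded in $L^2(\R^3\times(0,T))$ for each $T$. We apply the local energy estimate for the heat equation and the Aubin-Lions lemma. Along a further subsequence, $\varphi_n\to\varphi$ in $L^2_{\rm loc}(\R^3\times(0,\infty))$, $\varphi_n(t)\to\varphi(t)$ in distributions for every $t\geq 0$, and $\mathbf v_n\rightharpoonup\mathbf v$. For a.e.\ $t$ the field $\mathbf v-\cR\varphi$ lies in $L^4(\R^3)$ and has zero divergence and curl, so it vanishes. Hence $\varphi$ is admissible with datum $F_{J',s'}$, and
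\[
M_n(\phi_{J,s})\to|\mathbf M(\varphi)|,\qquad M_{n-1}(\phi_{J,s})\to|\mathbf M(\varphi^\sharp)| .
\]

\textbf{Propagation through the scales.} We claim that there is $n_0$ such that, for all $n_0\le n<J$ and $s\in[0,1]$,
\begin{enumerate}
\item[(a)] $M_n(\phi_{J,s})\le Q^{-25}$ implies $M_{n-1}(\phi_{J,s})\le Q^{-25}$;
\item[(b)] $M_n(\phi_{J,s})\ge Q^{-13}$ implies $M_{n-1}(\phi_{J,s})\ge Q^{-13}$;
\item[(c)] $M_{J-1}(\phi_{J,0})\le Q^{-25}$ and $M_{J-1}(\phi_{J,1})\ge Q^{-13}$.
\end{enumerate}
If (a) or (b) failed along a sequence with $n\to\infty$, the blow-up limit would contradict Lemma \ref{lem-switch} and \eqref{obs}. For (c), take $n=J-1\to\infty$. When $s=0$ the limit has $\theta_0=0$, so $\theta=0$ by the energy estimate, and $\mathbf M(\varphi)=0$. When $s=1$ it has $\theta_0=-h_1$, so $m_3(\varphi)\le-1$ by \eqref{m} and \eqref{sign}. The claim follows.

\textbf{Conclusion of the proof.} By downward induction on $n$, for every $J>n_0$,
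\[
M_{n_0}(\phi_{J,0})\le Q^{-25},\qquad M_{n_0}(\phi_{J,1})\ge Q^{-13}.
\]
Let $a\in[Q^{-25},Q^{-13}]$. By continuity in $s$ there is $s_J$ with $M_{n_0}(\phi_{J,s_J})=a$. By Theorem \ref{th-ex}, a subsequence of $\phi_{J,s_J}$ converges, weakly in $L^2$ at every time, to a weak solution $\phi^a$ with datum $\phi_0$. Then $M_{n_0}(\phi^a)=a$, so the solutions $\phi^a$ are pairwise distinct. Finally, every weak solution with datum $\phi_0$ satisfies a bound of the form \eqref{L4}. Thus $\phi\bu\in L^2(0,T;L^2)$, and $b\pa_t\phi\in L^2(0,T;V^*)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The uniqueness assertions follow from Theorem \ref{th-reg} and $H^{1/2}\subset L^3$. The data \eqref{datum} lie in $L^{3,\infty}$, and they are dense in $L^p$ for $p<3$, because $L^3$ is. For $i\ge0$ we have $\|g_i\|_{H^s}\le C\lm^{i(s-1/2)}$. So a smooth cutoff of $F$ lies in $H^s$ for all $s<1/2$, and it gives a datum of the form \eqref{datum}. Lastly, let $U_k$ be the interior, in $L^p$, of the set of data whose weak solutions all lie within $1/k$ of each other in $C([0,k];L^2)$. By \eqref{stab}, $U_k\supset L^3$. Hence $\bigcap_kU_k$ is a dense $G_\delta$ set, and uniqueness holds on it.
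\end{proof}

\section{Conclusion and Remarks}
The layered Darcy-Boussinesq system is globally well posed, for arbitrary porosity jumps, when the datum lies in the scale-invariant space $L^d$. For $d=2$ this is the energy space. For $d=3$ uniqueness is lost already in $L^{3,\infty}$, and neither the energy equality nor smoothness for positive time restores it. In particular, a phase space smaller than $L^2$, such as the one used in \cite{SWW}, is necessary if the weak solutions are to form a semigroup.

Some questions remain. First, our profile $F$ changes sign, and we do not know whether uniqueness can fail for nonnegative data. Second, $F$ is only discretely self-similar, and it would be interesting to find a homogeneous example. Third, we have not considered data outside $L^2$; we expect a similar construction to give non-uniqueness in $L^{2,\infty}$ when $d=2$.

\begin{thebibliography}{HQSZ}
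\bibitem[ABC]{ABC} D. Albritton, E. Bru\'e and M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier-Stokes equations}, Ann. of Math. 196 (2022), 415--455.
\bibitem[BCC]{BCC} P. Bonicatto, G. Ciampa and G. Crippa, \emph{Weak and parabolic solutions of advection-diffusion equations with rough velocity field}, J. Evol. Equ. 24 (2024).
\bibitem[CIJP]{CIJP} M. Cadiot, A. Ionescu, H. Jia and S. Palasek, \emph{On the non-uniqueness of solutions of the axi-symmetric swirl-free Navier-Stokes equations, II}, arXiv:2611.27984.
\bibitem[CNW]{CNW} Y. Cao, W. Niu and X. Wang, \emph{Well-posedness and regularity of the Darcy-Boussinesq system in layered porous media}, Discrete Contin. Dyn. Syst. Ser. B 30 (2025), 4764--4783. Numbering refers to arXiv:2310.15088.
\bibitem[CGP]{CGP} J.-Y. Chemin, I. Gallagher and M. Paicu, \emph{Global regularity for some classes of large solutions to the Navier-Stokes equations}, Ann. of Math. 173 (2011), 983--1012.
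\bibitem[CP]{CP} M. P. Coiculescu and S. Palasek, \emph{Non-uniqueness of smooth solutions of the Navier-Stokes equations from critical data}, arXiv:2503.14699.
\bibitem[CFG]{CFG} D. C\'ordoba, D. Faraco and F. Gancedo, \emph{Lack of uniqueness for weak solutions of the incompressible porous media equation}, Arch. Ration. Mech. Anal. 200 (2011), 725--746.
\bibitem[DL]{DL} H. Dong and Z. Li, \emph{The conormal and Robin boundary value problems in nonsmooth domains satisfying a measure condition}, J. Funct. Anal. 281 (2021), 109167.
\bibitem[DW]{DW} H. Dong and X. Wang, \emph{Sharp material interface limit of the Darcy-Boussinesq system}, SIAM J. Appl. Math. 85 (2025), 1621--1642.
\bibitem[Fa]{Fa} P. Fabrie, \emph{Solutions fortes et comportement asymptotique pour un mod\`ele de convection naturelle en milieu poreux}, Acta Appl. Math. 7 (1986), 49--77.
\bibitem[HQSZ]{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, \emph{A viscous cascade construction of nonunique Leray-Hopf solutions to the unforced 3D Navier-Stokes equations}, arXiv:2611.06117.
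\bibitem[HWY]{HWY} T. Y. Hou, Y. Wang and C. Yang, \emph{Nonuniqueness of Leray-Hopf solutions to the unforced incompressible 3D Navier-Stokes equation}, arXiv:2509.25116.
\bibitem[JS]{JS} H. Jia and V. \v{S}ver\'ak, \emph{Are the incompressible 3d Navier-Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. 268 (2015), 3734--3766.
\bibitem[LL]{LL} Z. Lei and F. Lin, \emph{Global mild solutions of Navier-Stokes equations}, Comm. Pure Appl. Math. 64 (2011), 1297--1304.
\bibitem[LT]{LT} H. V. Ly and E. S. Titi, \emph{Global Gevrey regularity for the B\'enard convection in a porous medium with zero Darcy-Prandtl number}, J. Nonlinear Sci. 9 (1999), 333--362.
\bibitem[MS]{MS} F. Mengual and M. Solera, \emph{Sharp nonuniqueness for the forced 2D Navier-Stokes and dissipative SQG equations}, arXiv:2601.00331.
\bibitem[Na]{Na} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. 80 (1958), 931--954.
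\bibitem[NB]{NB} D. A. Nield and A. Bejan, \emph{Convection in Porous Media}, 5th ed., Springer, 2017.
\bibitem[Pa]{Pa} S. Palasek, \emph{Non-uniqueness in the Leray-Hopf class for a dyadic Navier-Stokes model}, arXiv:2407.06179.
\bibitem[Sc]{Sc} M. E. Schonbek, \emph{$L^2$ decay for weak solutions of the Navier-Stokes equations}, Arch. Ration. Mech. Anal. 88 (1985), 209--222.
\bibitem[SW]{SW} K. Sha and X. Wang, \emph{Vanishing layer thickness limit of convection in multilayer porous media}, arXiv:2512.00430.
\bibitem[SWW]{SWW} K. Sha, X. Wang and H. Wu, \emph{Asymptotic long-time behavior of Darcy-Boussinesq convection in layered porous media with narrow transition zones}, arXiv:2603.01362.
\end{thebibliography}

\end{document}
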